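\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{condition}{Condition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\nt}{\nabla_{\!\rm tan}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title{Energy-Critical Klein--Gordon Equation\\ and Polynomial Scattering Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the global Strichartz norms of solutions to the defocusing
quintic Klein--Gordon equation in $\R^3$ are bounded by a fixed power of
the energy. No symmetry or smallness is assumed. As a consequence we
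obtain global regularity and scattering for large data for a
logarithmically supercritical Klein--Gordon equation.
\end{abstract}

AMS: 35L71, 35B40, 35B45, 44A12

\section{Introduction}
\subsection{Problem formulation}
Consider a real scalar field $u(t,x)$ of unit mass in $\R\times\R^3$ with
a repulsive self-interaction. Its evolution is described by the Cauchy problem
\begin{subequations}\label{kg}
\begin{gather}
u_{tt}-\Delta u+u+F'(u)=0,\\
u(0,x)=u_0(x),\quad u_t(0,x)=u_1(x).
\end{gather}
\end{subequations}
The conserved energy is
\begin{equation}\label{energy}
E(u)=\int_{\R^3}e\,dx,\quad e=\tfrac12\big(u_t^2+|\nabla u|^2\big)+N(u),
\quad N(u)=\tfrac12u^2+F(u).
\end{equation}
We are mainly concerned with the energy-critical potential $F(u)=u^6/6$.

Global solvability for subcritical potentials goes back to J\"orgens
\cite{J}, and large data scattering to Morawetz and Strauss \cite{MS}.
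For the critical power, the existence and regularity theory is due to
Struwe \cite{Stru}, Grillakis \cite{Gr}, and Shatah and Struwe \cite{SS}.
Nakanishi \cite{N} proved that all finite energy solutions of the
critical Klein--Gordon equation scatter, and that their global Strichartz
norms are bounded by some function of the energy; see also \cite{IMN}.
As noted in \cite{T1}, his induction on energy is expected to give a
function of tower-exponential growth. We know of no better published
bound for \eqref{kg}. For the massless equation Tao \cite{T1} obtained
the bound $C(1+E)^{CE^{105/2}}$ and raised the question of polynomial
growth, which holds for radial waves by the argument of Ginibre, Soffer
and Velo \cite{GSV}. Bounds of this kind determine how far one can go
beyond the critical power. For the massless equation Tao \cite{T2}
admitted a factor $\log(2+u^2)$ for radial data, and Roy \cite{R1} a
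small power of an iterated logarithm for general data. Global existence
for a Klein--Gordon equation with an iterated logarithm is treated in
\cite{R2}.

In this paper we obtain a polynomial bound for the massive equation. Two
scenarios have to be excluded. The energy might refocus many times at
small scales. It might also persist as a lump of unit size that wanders
along an irregular path. Because of the mass term, the dilation and
conformal identities give no information on the second scenario. We treat
the critical and the supercritical potentials together.

\begin{condition}\label{cond}
For some $\alpha\in[0,1]$,
\[
F(0)=0,\qquad F'(s)=s^5g(s),\qquad g(s)=\log^\alpha(2+s^2).
\]
\end{condition}

\begin{remark}\label{constants}
The letters $C$, $c$, $A$ stand for positive absolute constants, which
may change from line to line unless they carry a subscript. We write
$L^qL^r(J)$ for $L^q(J;L^r(\R^3))$ and $L^q(J)$ for $L^q(J\times\R^3)$.
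A dyadic number is an integer power of $2$.
\end{remark}

\begin{definition}
A classical solution of \eqref{kg} is a $C^\infty$ solution with
$u_0,u_1\in C_0^\infty(\R^3)$. A finite energy solution is a solution in
the sense of distributions such that
\[
(u,u_t)\in C(\R;H^1\times L^2),\qquad u\in L^4_{\rm loc}(\R;L^{12}(\R^3)).
\]
\end{definition}

Our main result is the following.

\begin{theorem}\label{main1}
There are absolute constants $C$ and $A$ with the following property. Let
$F(u)=u^6/6$ and $(u_0,u_1)\in H^1(\R^3)\times L^2(\R^3)$. Then the
unique finite energy solution of \eqref{kg} satisfies
\begin{equation}\label{mainbound}
\|u\|_{L^8(\R)}+\|u\|_{L^4L^{12}(\R)}\le C\,(1+E(u))^A .
\end{equation}
\end{theorem}

\begin{remark}
Both sides of \eqref{mainbound} are invariant under the change
$u\mapsto m^{1/2}u(mt,mx)$, so the same constants serve for every mass
$m>0$. Power growth cannot be avoided. Take $u_0=\lambda\varphi$ and
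$u_1=0$, where $\varphi\in C_0^\infty$ equals $1$ for $|x|\le2$. For
$|x|\le1$ and $0\le t\le1$ the solution is a periodic solution of
$h''+h+h^5=0$ with amplitude $\lambda$. Hence
$\|u\|_{L^8(\R)}\ge c\lambda\ge cE(u)^{1/6}$ for large $\lambda$. Our
proof gives a very large $A$, and we do not determine the best exponent.
\end{remark}

The second result concerns supercritical potentials.

\begin{theorem}\label{main2}
There is an absolute constant $\alpha_0\in(0,1]$ with the following
property. Let Condition \ref{cond} hold with $0\le\alpha\le\alpha_0$.
Then for all $u_0,u_1\in C_0^\infty(\R^3)$ problem \eqref{kg} has a
global classical solution. This solution is bounded on $\R\times\R^3$,
and there are solutions $v^\pm$ of the free Klein--Gordon equation such that
\[
\|u(t)-v^\pm(t)\|_{H^2}+\|u_t(t)-v^\pm_t(t)\|_{H^1}\to0
\quad\text{as }t\to\pm\infty .
\]
\end{theorem}

Sections \ref{prelim} and \ref{regular} contain auxiliary facts and
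introduce a class of truncated potentials. In Section \ref{radon} we
integrate the conservation laws over planes and show that time averages
of the potential energy decay at a power rate. This excludes the
wandering lump. Sections \ref{conformal} and \ref{local} deal with small
scales. There we cut a unit space-time cube into pieces, on each of which
the solution agrees, after a Lorentz transformation, with a solution of
half the energy. The induction on energy therefore has only $O(\log E)$
steps. In Section \ref{global} the two estimates are combined, and in
Section \ref{final} we deduce Theorems \ref{main1} and \ref{main2}.

\section{Preliminaries}\label{prelim}
\subsection{Linear Klein--Gordon equation}
Let $v_{tt}-\Delta v+v=h$ in $J\times\R^3$, where $J$ is any interval,
and let $a\in J$. We use two Strichartz estimates, see \cite{Stri,GV,IMN}:
\begin{multline}\label{str1}
\|(v,v_t)\|_{L^\infty(J;H^1\times L^2)}+\|v\|_{L^8(J)}+\|v\|_{L^4L^{12}(J)}\\
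\le C_0\big(\|(v,v_t)(a)\|_{H^1\times L^2}+\|h\|_{L^1L^2(J)}\big),
\end{multline}
\begin{equation}\label{str2}
\|v\|_{L^4(J)}\le C\big(\|(v,v_t)(a)\|_{H^{1/2}\times H^{-1/2}}
+\|h\|_{L^{4/3}(J)}\big).
\end{equation}
The H\"older inequality gives
\begin{equation}\label{holder}
\|v^5\|_{L^1L^2(J)}\le\|v\|_{L^8(J)}^2\|v\|_{L^4L^{12}(J)}^3 .
\end{equation}
For $t>0$ the fundamental solution is, see \cite{MS},
\begin{equation}\label{fund}
G(t,x)=\frac{\delta(t-|x|)}{4\pi t}-\frac{J_1(z)}{4\pi z}\,\mathbf 1_{|x|<t},
\qquad z=\sqrt{t^2-|x|^2},
\end{equation}
where the Bessel function satisfies $|J_1(z)|\le Cz^{-1/2}$ for all $z>0$.

\subsection{Angular Sobolev inequality. Finite sets}
Put $\rho=|x|$, $v_\rho=\rho^{-1}x\cdot\nabla v$ and
$\nt v=\nabla v-\rho^{-1}x\,v_\rho$. The first lemma is a standard
anisotropic form of the Sobolev inequality.

\begin{lemma}\label{sobolev}
Let $v\in C_0^\infty(\R^3)$, $a\ge0$ and $\Omega=\{|x|\ge a\}$. Then
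\[
\|v\|_{L^6(\Omega)}^3\le C\|\nabla v\|_{L^2(\Omega)}
\int_\Omega\big(|\nt v|^2+\rho^{-2}v^2\big)\,dx .
\]
\end{lemma}

\begin{lemma}\label{finite}
Let $\mathcal Z\subset\R^4$ be a finite set and $n\ge1$ an integer.
Suppose that for each $Z\in\mathcal Z$ the distances from $Z$ to the
other points of $\mathcal Z$ lie in at most $n$ intervals $[r,2r)$ with
dyadic $r$. Then $\mathcal Z$ has at most $16^{4n}$ points.
\end{lemma}

Both lemmas are proved in Appendix \ref{app}.

\section{Regularized problem}\label{regular}
Our argument produces many auxiliary solutions, all of which must be
global. For this reason we work with potentials that are quartic at infinity.

\begin{condition}\label{trunc}
The function $F\in C^\infty(\R)$ is a constant multiple of $s^4$ for
large $|s|$, and for some $\Lambda\ge1$ and all $s\in\R$,
\begin{equation}\label{class}
0\le 4F(s)\le sF'(s)\le8F(s),\qquad |F'(s)|\le\Lambda|s|^5 .
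\end{equation}
\end{condition}

\begin{lemma}\label{truncation}
Let $F$ satisfy Condition \ref{cond} and let $K\ge2$. There is a
potential $F_K$ which equals $F$ on $[-K,K]$ and satisfies Condition
\ref{trunc} with $\Lambda=2g(2K)$.
\end{lemma}
\begin{proof}
Since $0\le sg'\le2g$, we have $6F\le sF'\le8F$. Hence $H=F/s^4$ is
smooth and even, $0\le sH'\le4H$, and $H\le s^2g/6$. Take a smooth odd
function $\theta$ which is concave on $[0,\infty)$, equals $s$ on $[0,K]$
and is constant on $[2K,\infty)$. Then $0\le s\theta'/\theta\le1$ and
$|\theta|\le\min(|s|,2K)$. The function $F_K=s^4H(\theta(s))$ satisfies
$4F_K\le sF_K'\le8F_K$, and
$|F_K'|\le8|s|^3H(\theta)\le2g(2K)|s|^5$.
\end{proof}

\begin{remark}\label{standing}
From here to the end of Section \ref{global}, $F$ satisfies Condition
\ref{trunc}, $u$ is a classical solution of \eqref{kg}, $E>0$ is a number
such that $E(u)\le E$, and
\[
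M=1+\Lambda+E .
\]
\end{remark}

For a unit vector $\omega$ put
\begin{equation}\label{eomega}
e_\omega=e+u_t\,\omega\cdot\nabla u=\tfrac12|\nabla u+\omega u_t|^2+N(u).
\end{equation}
We write $e[v]$ and $e_\omega[v]$ for the densities of another solution $v$.

\begin{proposition}\label{basic}
For all data in $C_0^\infty$, problem \eqref{kg} has a unique global
classical solution. It has the following properties.
\begin{itemize}
\item[(i)] The data in the ball $|x-x_0|\le R$ at time $t_0$ determine
$u$ in the set $|t-t_0|+|x-x_0|\le R$. The energy in each time section of
this set does not exceed the energy in the ball at time $t_0$.
\item[(ii)] For every $(t,x)$,
\[
\int_{-\infty}^t\int_{|y-x|=t-s}N(u(s,y))\,dS\,ds\le E .
\]
\item[(iii)] For every unit vector $\omega$ and every $\gamma\ge1$ there
is a Lorentz boost $\mathcal L$ with Euclidean operator norm
$\|\mathcal L\|=\gamma$ such that $u\circ\mathcal L^{-1}$ is a classical
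solution and
\begin{equation}\label{boost}
E(u\circ\mathcal L^{-1})\le\gamma^{-1}E(u)+\gamma\int_{\R^3}e_\omega\,dx .
\end{equation}
The last integral does not depend on time.
\end{itemize}
\end{proposition}
\begin{proof}
Global existence is J\"orgens' theorem \cite{J}, since the nonlinearity
is cubic at infinity. Assertions (i) and (ii) are the finite speed of
propagation and the energy identity in a cone, whose flux density is at
least $N(u)$. The support of $u$ lies in a set $|x|\le R+|t|$, which
meets every spacelike hyperplane in a compact set. Hence a boosted
solution is classical, and by the divergence theorem the energy and the
momentum transform as a four-vector. For a boost along $\omega$ with
rapidity $\log\gamma$ and suitable orientation, the new energy equals
$\frac12\int(\gamma e_\omega+\gamma^{-1}e_{-\omega})\,dx$. Since
$e_{-\omega}\le2e$, we get \eqref{boost}.
\end{proof}

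We record the perturbative consequences of \eqref{str1}.

\begin{corollary}\label{small}
There is an absolute constant $c_0\in(0,1)$ such that the following holds
with $\eta=c_0M^{-5/2}$. Let $J$ be an interval with left endpoint $a$,
and let $v_a$ be the free Klein--Gordon wave with the same data as $u$ at
time $a$.
\begin{itemize}
\item[(i)] If $\Lambda E^2\le c_0$, then $\|u\|_{L^8(\R)}\le CE^{1/2}$.
\item[(ii)] If $\|u\|_{L^8(J)}\le2\eta$, then
\[
\|u\|_{L^4L^{12}(J)}\le CM^{1/2},\qquad C_0\|F'(u)\|_{L^1L^2(J)}\le\eta/4 .
\]
\item[(iii)] If $\|v_a\|_{L^8(J)}\le\eta$, then $\|u\|_{L^8(J)}\le2\eta$.
\end{itemize}
\end{corollary}
\begin{proof}
Let $X$ and $Y$ be the $L^8$ and $L^4L^{12}$ norms of $u$ on $[a,t]$.
They are continuous in $t$. By \eqref{str1} and \eqref{holder},
\[
X+Y\le C_0\big(\sqrt{2E}+\Lambda X^2Y^3\big).
\]
Assertion (i) follows by continuity. If $X\le2\eta$ and
$Y\le2C_0\sqrt{2M}$, then $C_0\Lambda X^2Y^3\le Cc_0\eta\le\eta/4$ for
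small $c_0$, and the bound on $Y$ improves. This proves (ii). Under the
hypothesis of (iii), the inequality $X\le2\eta$ implies
$X\le\eta+\eta/4$ by (ii) and \eqref{str1}, so it persists on $J$.
\end{proof}

By a \emph{cube} we mean a set
$Q=[t_Q,t_Q+\ell]\times(x_Q+[0,\ell]^3)$. Its side is $\ell=\ell(Q)$ and
its corner is $X_Q=(t_Q,x_Q)$. We denote by $B_Q$ the ball
$|x-x_Q|\le4\ell$ in $\R^3$. We also fix $\chi\in C_0^\infty(\R^3)$ such
that $0\le\chi\le1$, $\chi=1$ for $|x|\le3$, and $\chi=0$ for $|x|\ge4$.
Note that $N(\chi u)\le N(u)$ by \eqref{class}.

\section{Radon transform}\label{radon}
This section contains the estimate for long time intervals. Put
\[
P=uF'(u)\ge0 .
\]

\begin{theorem}\label{radontheorem}
Let $J$ be an interval with integer endpoints and of length $L\ge1$. Then
\begin{equation}\label{average}
\int_J\int_{\R^3}P\,dxdt\le C\Lambda^{3/5}E^{11/5}L^{13/15}.
\end{equation}
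\end{theorem}

We integrate the conservation laws over parallel planes, test the
momentum equation with a primitive of the density, and apply the Cauchy
inequality. This scheme was used by Plotnikov and Weigant \cite{PW} for a
viscous gas and by Planchon and Vega \cite{PV} for the Schr\"odinger
equation. It is related to Bony's functional \cite{Bo} and to the
interaction Morawetz inequality of \cite{CKSTT}. In our case the momentum
flux has no sign. The unsigned part is a second derivative of $u^2$, and
we make it small by mollifying in space and time at a \emph{large} scale.

Let $r=L^{1/3}$ and $k(t,s)=c\exp(-\sqrt{1+t^2+s^2})$ with $\int k=1$.
Put $k_r=r^{-2}k(\cdot/r)$, so that $|\nabla^2k_r|\le Cr^{-2}k_r$. Fix
$j\in\{1,2,3\}$, write $u_j=\partial_{x_j}u$, and define the mollified
Radon transform
\[
[h](t,s)=\int_{\R^4}k_r(t-t',s-x_j)\,h(t',x)\,dxdt' .
\]
We apply it only to functions with $|h|\le Ce$. For these, $[h]$ is
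smooth and decays exponentially in $s$ together with its derivatives,
locally uniformly in $t$. Moreover,
\begin{equation}\label{sup}
\int_\R[e]\,ds\le E,\qquad 0\le[e]\le CE/r .
\end{equation}
Introduce the Lagrangian density
$\Pi=\frac12(u_t^2-|\nabla u|^2)-N(u)$ and the quantity
\[
\mathcal D=[e]\,[u_j^2+\Pi]-[u_tu_j]^2 .
\]

\begin{lemma}\label{bony}
For every bounded interval $J'$ we have
$\int_{J'}\int_\R\mathcal D\,dsdt\le2E^2$.
\end{lemma}
\begin{proof}
The conservation laws $\partial_te=\dv(u_t\nabla u)$ and
$\partial_t(u_tu_j)=\dv(u_j\nabla u)+\partial_{x_j}\Pi$ give
\[
\partial_t[e]=\partial_s[u_tu_j],\qquad
\partial_t[u_tu_j]=\partial_s[u_j^2+\Pi].
\]
Let $H(t,s)=\int_{-\infty}^s[e](t,s')\,ds'$. Then $H_t=[u_tu_j]$, and
integration by parts yields
\[
\frac d{dt}\int_\R[u_tu_j]\,H\,ds=-\int_\R\mathcal D\,ds .
\]
Since $|u_tu_j|\le e$, the integral on the left is at most $E^2$ in
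absolute value.
\end{proof}

\begin{lemma}\label{det}
Let $W=[\,|\nabla u|^2-u_j^2+2N(u)\,]$. Then
$\mathcal D\ge\frac14[P]\,W-Cr^{-2}[e]^2$.
\end{lemma}
\begin{proof}
We have $e=u_t^2-\Pi$ and $W=[u_t^2-u_j^2-2\Pi]$. The Cauchy inequality
gives $[u_tu_j]^2\le[u_t^2][u_j^2]$. Therefore
\[
\mathcal D\ge[\Pi]\,[u_t^2-u_j^2-\Pi]=[\Pi]\,W+[\Pi]^2\ge[\Pi]\,W .
\]
Equation \eqref{kg} implies
\[
\Pi=\tfrac14(\partial_t^2-\Delta)(u^2)+\tfrac12P-F(u).
\]
Since $F(u)\le P/4$ and $u^2\le2e$, it follows that
\[
[\Pi]\ge\tfrac14[P]+\tfrac14(\partial_t^2-\partial_s^2)[u^2]
\ge\tfrac14[P]-Cr^{-2}[e].
\]
We conclude by means of the inequalities $0\le W\le2[e]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{radontheorem}]
Let $J'=J+[-r,r]$, so that $|J'|\le3L$. Lemmas \ref{bony}, \ref{det} and
\eqref{sup} give
\begin{equation}\label{PW}
\int_{J'}\int_\R[P]\,W\,dsdt\le CE^2(1+Lr^{-3})\le CE^2 .
\end{equation}
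Divide $J\times\R^3$ into unit cubes $Q$ and put
\[
P_Q=\int_QP\,dxdt,\qquad D_Q=\int_Q(|\nabla u|^2+u^2)\,dxdt .
\]
If $(t',x)$ and $(t'',y)$ lie in the same cube, then
\[
\int_{J'}\int_\R k_r(t-t',s-x_j)\,k_r(t-t'',s-y_j)\,dsdt\ge cr^{-2}.
\]
All integrands in \eqref{PW} are nonnegative. Summing \eqref{PW} over
$j=1,2,3$ we obtain
\begin{equation}\label{PD}
\sum_QP_QD_Q\le CE^2L^{2/3}.
\end{equation}
Let $d_Q(t)$ be the integral of $|\nabla u|^2+u^2$ over the time section
of $Q$. By \eqref{class} and the Sobolev inequality,
$P_Q\le C\Lambda\int d_Q^3\,dt$. By Proposition \ref{basic}(i),
$d_Q(t)\le2\int_{B_Q}e(t_Q,x)\,dx\le2E$. Hence
\[
P_Q\le C\Lambda E^2D_Q,\qquad
P_Q^{1/3}\le C\Lambda^{1/3}\int_{B_Q}e(t_Q,x)\,dx .
\]
Together with \eqref{PD} this gives $\sum P_Q^2\le C\Lambda E^4L^{2/3}$
and $\sum P_Q^{1/3}\le C\Lambda^{1/3}EL$. Now \eqref{average} follows
from the H\"older inequality
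$\sum P_Q\le(\sum P_Q^2)^{2/5}(\sum P_Q^{1/3})^{3/5}$.
\end{proof}

\section{Conformal estimates}\label{conformal}
We turn to small scales. We show that at most dyadic distances from a
given point the energy moves almost along the light rays through that
point. For $Z=(t_0,x_0)$ and dyadic $r\le2$ put
\[
\beta_Z(r)=rE+r^{-2}\int_{|x-x_0|\le8r}\big(|x-x_0|^2e+u^2\big)(t_0,x)\,dx .
\]
The term $rE$ only serves to make $\beta_Z(r)$ positive. Summing a
geometric series and using the Hardy inequality we get
\begin{equation}\label{betasum}
\sum_{r\le2}\beta_Z(r)\le4E+C\int_{\R^3}\Big(e+\frac{u^2}{|x-x_0|^2}\Big)dx
\le C_1E .
\end{equation}
In the rest of this section $Z=(0,0)$ and $\beta=\beta_Z(r)$.

\begin{proposition}\label{confprop}
Let $r\le2$, $|t|\le3r$ and $D=\{x:\ r/2\le|(t,x)|\le4r\}$. There is a
function $q\ge0$ on $D$ such that
\begin{equation}\label{conf1}
\int_Dq\,dx\le C\beta,\qquad\int_Du(t,x)^6\,dx\le CE\beta^2,
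\end{equation}
and for every $y\in\R^3$ there is a unit vector $\omega$ with
\begin{equation}\label{conf2}
e_\omega(t,x)\le C\big(q(x)+r^{-2}|x-y|^2e(t,x)\big)\quad\text{for a.e. }x\in D .
\end{equation}
\end{proposition}

Let $v$ be the classical solution with data $\chi(x/2r)(u_0,u_1)$. Then
$E(v)\le CE$ by the Hardy inequality, and $v=u$ for $|t|+|x|\le6r$. In
particular $v=u$ near $\{t\}\times D$. Put
\[
\Phi=tv_t+\rho v_\rho,\qquad\Psi=tv_\rho+\rho v_t .
\]
The next lemma is a local version of the classical conformal energy
estimate, see \cite{Stra} and \cite[Ch.~6]{H}.

\begin{lemma}\label{conflemma}
For $|t|\le6$,
\[
\int_{\R^3}\Big(\Phi^2+\Psi^2+(t^2+\rho^2)
\big(|\nt v|^2+\rho^{-2}v^2+N(v)\big)\Big)dx\le Cr^2\beta .
\]
\end{lemma}
\begin{proof}
By time reversal we may assume $t\ge0$. Let
\[
\mathcal C(t)=\int_{\R^3}\big((t^2+\rho^2)e[v]+2t\rho v_tv_\rho+2tvv_t-v^2\big)\,dx .
\]
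Expanding the squares and using $\int\rho\,\partial_\rho(v^2)\,dx=-3\int v^2dx$
we find
\[
\mathcal C=\int_{\R^3}\Big(\tfrac12(\Phi+2v)^2+\tfrac12\Psi^2
+(t^2+\rho^2)\big(\tfrac12|\nt v|^2+N(v)\big)\Big)dx .
\]
Next,
\[
(\Phi+v)^2+(\Psi+tv/\rho)^2-(\Phi+2v)^2-\Psi^2
=\dv\big((t^2\rho^{-2}-1)\,x\,v^2\big),
\]
and the right side has zero integral. Hence each of the functions
$\Phi+2v$, $\Phi+v$, $\Psi$, $\Psi+tv/\rho$ has $L^2$ norm at most
$\sqrt{2\mathcal C}$. Taking differences we see that
$\|v\|_{L^2}^2\le8\mathcal C$ and $\|tv/\rho\|_{L^2}^2\le8\mathcal C$.
Thus the integral in the lemma is at most $C\mathcal C(t)$.

The equation gives $\frac d{dt}\int\rho^2e[v]\,dx=-2\int\rho v_tv_\rho\,dx$ and
\begin{gather*}
\frac d{dt}\int\rho v_tv_\rho\,dx
=\int\big(\tfrac12|\nabla v|^2-\tfrac32v_t^2+3N(v)\big)dx,\\
\frac d{dt}\int vv_t\,dx=\int\big(v_t^2-|\nabla v|^2-vN'(v)\big)dx .
\end{gather*}
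Therefore, by \eqref{class},
\[
\mathcal C'(t)=2t\int\big(v^2+4F(v)-vF'(v)\big)dx\le16t\,\mathcal C(t).
\]
Since $\mathcal C(0)\le\int\rho^2e[v](0,x)\,dx\le Cr^2\beta$, the
Gronwall inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{confprop}]
Let $\epsilon=1$ if $t\ge0$ and $\epsilon=-1$ otherwise. Put
$\nu(x)=\epsilon x/\rho$ and
\[
q(x)=e_{\nu(x)}(t,x)+u_t(t,x)^2\,\mathbf 1_{\rho<r/4}.
\]
We have $2e_\nu[v]=(v_t+\epsilon v_\rho)^2+|\nt v|^2+2N(v)$ and
\[
(|t|+\rho)(v_t+\epsilon v_\rho)=\epsilon\Phi+\Psi,\qquad
(t^2-\rho^2)v_t=t\Phi-\rho\Psi .
\]
In $D$ we have $t^2+\rho^2\ge r^2/4$, and hence $t^2-\rho^2\ge r^2/8$ when
$\rho<r/4$. So the first inequality in \eqref{conf1} follows from Lemma
\ref{conflemma}. The second follows from the same lemma and Lemma
\ref{sobolev} with $\Omega=\{x:\ t^2+\rho^2\ge r^2/4\}$.

Take $\omega=\epsilon y/|y|$, or any unit vector if $y=0$. By
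\eqref{eomega}, $e_\omega\le2e_\nu+|\omega-\nu|^2u_t^2$. Since
$|\omega-\nu(x)|\le\min(2,\,2|x-y|/\rho)$, we obtain \eqref{conf2}.
\end{proof}

\section{Local $L^8$ estimates}\label{local}
Here we bound the solution on time intervals of unit length.

\begin{theorem}\label{localtheorem}
For every interval $J$ of length $1$,
\[
\int_J\int_{\R^3}u^8\,dxdt\le CM^A .
\]
\end{theorem}

The proof is an induction on energy, a method introduced by Bourgain
\cite{B}. Lorentz transformations were used to lower the energy of a
minimal solution by Kenig and Merle \cite{KM}. We apply a different
transformation to each small cube. There are four steps. We first attach
a reduced energy to a cube and then estimate it by Proposition
\ref{confprop}. Next we show that it is at most $E/2$ for all cubes which
are far from a bounded number of points. Finally we sum over a covering.

Fix the potential $F$, let $Q_0=[0,1]^4$, and put
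\[
S(E)=\sup\Big\{\int_{Q_0}w^8\,dxdt:\ w\text{ is a classical solution, }
E(w)\le E\Big\}.
\]

\subsection{Step 1. Reduced energy of a cube}
Let $Q$ be a cube with side $\ell\le1$. Let $w_Q$ be the classical
solution whose data at time $t_Q$ are those of $u$ multiplied by
$\chi((x-x_Q)/\ell)$. Since $1+\sqrt3<3$, we have $w_Q=u$ in $Q$. Define
\[
m(Q)=\min\big\{E(w_Q\circ\mathcal L^{-1}):\ \mathcal L\text{ is a boost, }
\|\mathcal L\|\le2/\ell\big\}.
\]

\begin{lemma}\label{reduced}
We have
\begin{equation}\label{red1}
\int_Qu^8\,dxdt\le4^4S(m(Q)).
\end{equation}
For every unit vector $\omega$ and every $\gamma\in[1,2/\ell]$,
\begin{equation}\label{red2}
m(Q)\le C\Big(\gamma^{-1}\int_{B_Q}e\,dx+\gamma\int_{B_Q}e_\omega\,dx
+\gamma\|u\|_{L^6(B_Q)}^2\Big),
\end{equation}
where the right side is taken at time $t_Q$.
\end{lemma}
\begin{proof}
Boosts preserve Lebesgue measure. If $\|\mathcal L\|\le2/\ell$, then
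$\mathcal LQ$ has diameter at most $4$ and is covered by $4^4$ translates
of $Q_0$. This gives \eqref{red1}. At time $t_Q$ the data of $w_Q$ are
supported in $B_Q$, and by \eqref{eomega}
\[
e[w_Q]\le2e+C\ell^{-2}u^2,\qquad e_\omega[w_Q]\le2e_\omega+C\ell^{-2}u^2 .
\]
Since $\ell^{-2}\int_{B_Q}u^2dx\le C\|u\|_{L^6(B_Q)}^2$, estimate
\eqref{red2} follows from \eqref{boost}.
\end{proof}

\subsection{Step 2. Cubes at a given distance from a point}
\begin{lemma}\label{shell}
Let $Z\in\R^4$, let $r\le2$ be dyadic, and let $\mu\in(0,1/16]$ satisfy
$\beta_Z(r)\le\mu^3E$. Let $Q_i$ be cubes with disjoint interiors, a
common side $\ell\le\mu r$ and a common initial time. Suppose that
$3r/4\le|X_{Q_i}-Z|\le3r$ for all $i$. Then
\[
\Big(\sum_im(Q_i)^3\Big)^{1/3}\le C_2\,\mu E .
\]
\end{lemma}
\begin{proof}
We may assume $Z=0$. Apply Proposition \ref{confprop} at the common
initial time. The balls $B_i=B_{Q_i}$ have radius at most $r/4$, so they
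lie in $D$. They have bounded overlap. In \eqref{red2} take
$\gamma=1/\mu\le2/\ell$, and take the vector $\omega$ which corresponds
to $y=x_{Q_i}$ in \eqref{conf2}. We get
\[
m(Q_i)\le C\Big(\mu\int_{B_i}e\,dx+\mu^{-1}\int_{B_i}q\,dx
+\mu^{-1}\|u\|_{L^6(B_i)}^2\Big).
\]
By \eqref{conf1}, with $\beta=\beta_Z(r)$,
\[
\Big(\sum_im(Q_i)^3\Big)^{1/3}
\le C\big(\mu E+\mu^{-1}\beta+\mu^{-1}(E\beta^2)^{1/3}\big)\le C\mu E .
\qedhere
\]
\end{proof}

\subsection{Step 3. Concentration points}
Fix a dyadic absolute constant $\delta\le1/16$ with $C_2\delta\le1/2$.

\begin{proposition}\label{points}
There is a nonempty set $\mathcal Z\subset Q_0$ of at most $C$ points
with the following property. If a dyadic subcube $Q$ of $Q_0$ satisfies
\begin{equation}\label{far}
\ell(Q)\le\tfrac12\delta\,\dist(X_Q,\mathcal Z),
\end{equation}
then $m(Q)\le E/2$.
\end{proposition}
\begin{proof}
Call a dyadic subcube of $Q_0$ \emph{heavy} if $m(Q)>E/2$. Since $u$ is
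smooth, \eqref{red2} with $\gamma=1$ shows that $m(Q)\to0$ uniformly as
$\ell(Q)\to0$. So there are finitely many heavy cubes. If there are none,
take $\mathcal Z=\{0\}$.

Otherwise go through the heavy cubes in order of nondecreasing side.
Select $Q$ if $\ell(Q)\le\frac12\delta|X_Q-X_{Q'}|$ for every previously
selected $Q'$. Let $\mathcal Z$ be the set of corners of the selected
cubes. A heavy cube satisfying \eqref{far} would have been selected. Then
$X_Q\in\mathcal Z$, which contradicts \eqref{far}.

It remains to count the points. Let $Z$ and $Z'$ be the corners of two
distinct selected cubes $Q$ and $Q'$. Let $r\le|Z-Z'|<2r$ with $r$
dyadic, so that $r\le2$. Because of the ordering, \emph{both} sides are at
most $\frac12\delta|Z-Z'|\le\delta r$. If $\beta_Z(r)\le\delta^3E$, then
Lemma \ref{shell} with $\mu=\delta$ gives $m(Q')\le E/2$, which is false.
Hence $\beta_Z(r)>\delta^3E$. By \eqref{betasum}, for a given $Z$ this
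happens for at most $C_1\delta^{-3}$ values of $r$. Now apply Lemma
\ref{finite}.
\end{proof}

\subsection{Step 4. Proof of Theorem \ref{localtheorem}}
For $Z\in\mathcal Z$ and dyadic $r\le2$, let $\mu_*$ be the least dyadic
number with $\beta_Z(r)\le\mu_*^3E$, and put $\mu=\min(\mu_*,\delta/4)$.
Then $\mu^3E\le8\beta_Z(r)$. Let $\mathcal Q(Z,r)$ be the family of
dyadic subcubes of $Q_0$ with side $\mu r$ which contain a point $X$ such that
\[
r\le|X-Z|=\dist(X,\mathcal Z)<2r .
\]
The union $\mathcal Q$ of these families covers $Q_0\setminus\mathcal Z$.
For $Q\in\mathcal Q(Z,r)$ we have
\[
3r/4\le\dist(X_Q,\mathcal Z)\le|X_Q-Z|\le3r .
\]
Hence \eqref{far} holds, and $m(Q)\le E/2$. We claim that
\begin{equation}\label{onescale}
\sum_{Q\in\mathcal Q(Z,r)}m(Q)^4\le C\mu^3E^4\le C\beta_Z(r)E^3 .
\end{equation}
Suppose first that $\mu=\mu_*$. The cubes of the family have at most
$C/\mu$ different initial times. By Lemma \ref{shell} each of these times
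contributes at most $(C_2\mu E)^4$, which gives \eqref{onescale}.
Otherwise $\mu=\delta/4$ is an absolute constant, the family has at most
$C$ members, and \eqref{onescale} follows from $m(Q)\le E/2$.

Summing \eqref{onescale} with the help of \eqref{betasum} and Proposition
\ref{points} we obtain
\begin{equation}\label{cover}
\sum_{Q\in\mathcal Q}m(Q)^4\le CE^4,\qquad
\sup_{Q\in\mathcal Q}m(Q)\le E/2 .
\end{equation}
Put $\sigma(E)=\sup_{0<E'\le E}S(E')/E'^{\,4}$. By \eqref{red1} and
\eqref{cover}, $\int_{Q_0}u^8\le CE^4\sigma(E/2)$. This holds for every
$E>0$ and every classical solution with $E(u)\le E$, and $\sigma$ is
nondecreasing. Therefore
\[
\sigma(E)\le C_3\,\sigma(E/2)\quad\text{for all }E>0 .
\]
By Corollary \ref{small}(i), $\sigma(E)\le C$ when $\Lambda E^2\le c_0$.
This range is reached after at most $C\log M$ halvings. Hence
$\sigma(E)\le CM^A$.

Finally divide $J\times\R^3$ into unit cubes $Q$. Since $u^2\le2e$, we
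have $\sum_QE(w_Q)\le CE$. Consequently
\[
\int_J\int_{\R^3}u^8\,dxdt\le\sum_QS(E(w_Q))\le\sigma(CE)\,(CE)^4\le CM^A .
\]
The theorem is proved. \qed

\section{Global $L^8$ estimates}\label{global}
We now combine Theorems \ref{radontheorem} and \ref{localtheorem}.

\begin{theorem}\label{globaltheorem}
Under the assumptions of Remark \ref{standing},
\[
\|u\|_{L^8(\R)}+\|u\|_{L^4L^{12}(\R)}\le CM^A .
\]
\end{theorem}

We keep the notation $\eta$ and $v_a$ of Corollary \ref{small}. For
$a\le b\le t$ the Duhamel formula reads
\begin{equation}\label{duhamel}
(v_b-v_a)(t)=-\int_a^bG(t-s)*F'(u(s))\,ds .
\end{equation}
Following Morawetz and Strauss \cite{MS}, we split this integral
according to the age of the source and estimate it by the flux through
light cones; see also \cite{T1}.

\begin{lemma}\label{pointwise}
If $a\le b$, $\tau>0$ and $t\ge b+\tau$, then
\[
|(v_b-v_a)(t,x)|\le CM^2(\tau^{-1}+\tau^{-1/2}).
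\]
\end{lemma}
\begin{proof}
By \eqref{class}, $|F'(u)|\le\Lambda u^2$ for $|u|\le1$ and
$|F'(u)|\le8F(u)$ for $|u|\ge1$. Thus $|F'(u)|\le8\Lambda N(u)$. By
Proposition \ref{basic}(ii), the integral of $|F'(u)|$ over any backward
light cone is at most $8M^2$. So the first term of \eqref{fund}
contributes at most $CM^2/\tau$ to \eqref{duhamel}.

For the second term, foliate the region $|x-y|<t-s$ by the backward cones
$t-s-|x-y|=\xi$, $\xi>0$. On such a cone, for $s\le b$,
\[
z^2=(t-s)^2-|x-y|^2\ge\xi(t-s)\ge\xi\max(\xi,\tau).
\]
Hence this term contributes at most
\[
CM^2\int_0^\infty\big(\xi\max(\xi,\tau)\big)^{-3/4}d\xi\le CM^2\tau^{-1/2}.
\qedhere
\]
\end{proof}

\begin{lemma}\label{quiet}
There is an integer $L\le CM^A$ such that every interval $[k,k+L]$ with
integer $k\ge0$ contains a time $t_0$ for which
\[
\|v_{t_0}-v_0\|_{L^8([t_0,\infty))}\le3\eta/4 .
\]
\end{lemma}
\begin{proof}
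Let $B=CM^A\ge1$ be the bound of Theorem \ref{localtheorem}, and let
$C_4$ be a large absolute constant. Put
\[
n=\lceil B\eta^{-8}\rceil,\qquad T=\lceil C_4M^5\eta^{-4}\rceil,\qquad
\varepsilon=\eta^4\big(C_4M^5n^2TB\big)^{-1}.
\]
Let $L$ be a multiple of $T+1$. By Theorem \ref{radontheorem}, the
interval $[k,k+L]$ contains an interval $J=[j,j+T+1]$ such that
\[
\int_J\int_{\R^3}P\,dxdt\le CM^3(T+1)L^{-2/15}.
\]
Choose the least $L$ for which the right side is at most $\varepsilon$.
The numbers $n$, $T$, $\varepsilon^{-1}$ and $L$ are all bounded by $CM^A$.

Divide $[j+T,j+T+1]$ into $n$ equal parts. On one of them, say
$[t_1,t_0]$, the $L^8$ norm of $u$ is at most $\eta$. Write
\[
v_{t_0}-v_0=(v_j-v_0)+(v_{t_1}-v_j)+(v_{t_0}-v_{t_1})=:w_1+w_2+w_3 .
\]
Below, the norms of $w_i$ are taken over $[t_0,\infty)\times\R^3$. By
\eqref{str1} and Corollary \ref{small}(ii), $\|w_3\|_{L^8}\le\eta/4$.

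Lemma \ref{pointwise} gives $\|w_1\|_{L^\infty}\le CM^2T^{-1/2}$. Since
$w_1$ is a difference of two free waves with energy at most $E$,
\eqref{str2} gives $\|w_1\|_{L^4}\le CM^{1/2}$. Hence
\[
\|w_1\|_{L^8}^8\le\|w_1\|_{L^\infty}^4\|w_1\|_{L^4}^4
\le CM^{10}T^{-2}\le CC_4^{-2}\eta^8 .
\]

Lemma \ref{pointwise} also gives $\|w_2\|_{L^\infty}\le CM^2n$. By
\eqref{class}, $|F'(u)|^{6/5}\le\Lambda^{1/5}P$ and
$|F'(u)|^{8/5}\le\Lambda^{8/5}u^8$. From \eqref{duhamel}, \eqref{str2}
and the H\"older inequality we get, with integrals over $J\times\R^3$,
\[
\|w_2\|_{L^4}^4\le C\Big(\int|F'(u)|^{4/3}\Big)^3
\le C\Big(\int|F'(u)|^{6/5}\Big)^2\int|F'(u)|^{8/5}
\le CM^2\varepsilon^2TB .
\]
Hence $\|w_2\|_{L^8}^8\le CM^{10}n^4\varepsilon^2TB\le CC_4^{-2}\eta^8$.
For $C_4$ large, the $L^8$ norms of $w_1$ and $w_2$ are at most $\eta/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{globaltheorem}]
By time reversal it is enough to consider $t\ge0$. By \eqref{str1},
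$[0,\infty)$ can be divided into at most $CM^4\eta^{-8}$ intervals $I$
with $\|v_0\|_{L^8(I)}\le\eta/4$. Let $a$ be the left endpoint of such an
interval, and let $t_0$ be given by Lemma \ref{quiet} with
$k=\lceil a\rceil$. By Theorem \ref{localtheorem},
\[
\int_a^{t_0}\int_{\R^3}u^8\,dxdt\le(L+1)B .
\]
On the remaining part $I\cap[t_0,\infty)$, if it is nonempty, the $L^8$
norm of $v_{t_0}$ is at most $\eta$. By Corollary \ref{small}(iii) the
$L^8$ norm of $u$ there is at most $2\eta$. Summation over $I$ gives the
$L^8$ bound.

Now divide $[0,\infty)$ into at most $1+\eta^{-8}\|u\|_{L^8(\R)}^8$
intervals on which the $L^8$ norm of $u$ is at most $\eta$. Corollary
\ref{small}(ii) then gives the $L^4L^{12}$ bound.
\end{proof}

\section{Proof of Theorems \ref{main1} and \ref{main2}}\label{final}
\subsection{Proof of Theorem \ref{main2}}
Let $F$ satisfy Condition \ref{cond}. A classical solution exists locally
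in time and can be continued as long as it stays bounded. Let $J\ni0$ be
a compact subinterval of its maximal interval of existence, and put
$K=2+\|u\|_{L^\infty(J)}$. On $J$ the function $u$ coincides with the
global solution for the potential $F_K$ of Lemma \ref{truncation}, and
the two energies are equal. Theorem \ref{globaltheorem} yields
\begin{equation}\label{apriori}
\|u\|_{L^8(J)}+\|u\|_{L^4L^{12}(J)}\le CM^{A_1},\qquad M=1+2g(2K)+E(u),
\end{equation}
with an absolute constant $A_1$.

For $|s|\le K$ we have $|F''(s)|\le7s^4g(s)\le7Ms^4$. Therefore
\begin{equation}\label{H1source}
\|F'(u(t))\|_{H^1}\le CM\|u(t)\|_{L^{12}}^4\|u(t)\|_{H^2},\qquad t\in J .
\end{equation}
Apply the energy inequality to $u$ and $\nabla u$. The Gronwall
inequality and \eqref{apriori} give
\begin{equation}\label{H2}
\sup_{t\in J}\|(u,u_t)(t)\|_{H^2\times H^1}
\le C\|(u_0,u_1)\|_{H^2\times H^1}\exp\big(CM^{4A_1+1}\big).
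\end{equation}
Since $H^2(\R^3)\subset L^\infty(\R^3)$, we obtain
\[
\log K\le C_*\big(1+(\log K)^{\alpha(4A_1+1)}\big),
\]
where $C_*$ depends only on the data. Put $\alpha_0=(8A_1+2)^{-1}$. For
$\alpha\le\alpha_0$ this inequality bounds $K$ independently of $J$. Hence
$u$ is global and bounded, and \eqref{apriori}--\eqref{H2} hold with
$J=\R$. They imply $F'(u)\in L^1(\R;H^1)$. So the Duhamel integral
converges in $H^2\times H^1$ as $t\to\pm\infty$, which is the scattering
assertion. \qed

\subsection{Proof of Theorem \ref{main1}}
Take $\alpha=0$ in the preceding argument. Then $g=1$, classical
solutions are global, and \eqref{apriori} is \eqref{mainbound}. For two
finite energy solutions we have
\[
\|u^5-\tilde u^5\|_{L^2}\le
C\big(\|u\|_{L^{12}}^4+\|\tilde u\|_{L^{12}}^4\big)\|u-\tilde u\|_{H^1}.
\]
By \eqref{str1} and the Gronwall inequality, their distance in
$C(J;H^1\times L^2)$ is at most the distance between their data
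multiplied by
\[
C\exp\big(C\|u\|_{L^4L^{12}(J)}^4+C\|\tilde u\|_{L^4L^{12}(J)}^4\big).
\]
This gives uniqueness. Now approximate $(u_0,u_1)$ in $H^1\times L^2$ by
data in $C_0^\infty$. The energies converge, so the corresponding
classical solutions are bounded in $L^4L^{12}(\R)$ and form a Cauchy
sequence in $L^\infty(\R;H^1\times L^2)$. The limit is a finite energy
solution, and it satisfies \eqref{mainbound} by the Fatou lemma. \qed

\appendix
\section{Proof of Lemmas \ref{sobolev} and \ref{finite}}\label{app}
\paragraph{Proof of Lemma \ref{sobolev}.}
The embedding $W^{1,1}(\mathbb S^2)\subset L^2(\mathbb S^2)$, applied to
$h^3$, and the Cauchy inequality give
\[
\int_{\mathbb S^2}h^6\le C\int_{\mathbb S^2}h^4\,
\int_{\mathbb S^2}\big(|\nabla_{\mathbb S^2}h|^2+h^2\big).
\]
Take $h(\vartheta)=v(\rho\vartheta)$, multiply by $\rho^2$ and integrate
over $\rho\ge a$. We get
\[
\int_\Omega v^6dx\le C\sup_{\rho\ge a}\Big(\rho^2\int_{\mathbb S^2}
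v(\rho\vartheta)^4d\vartheta\Big)\int_\Omega\big(|\nt v|^2+\rho^{-2}v^2\big)dx .
\]
Integration along rays from infinity shows that the supremum is at most
\[
4\int_\Omega|v|^3|v_\rho|\,dx\le4\|v\|_{L^6(\Omega)}^3\|\nabla v\|_{L^2(\Omega)}.
\]
Dividing by $\|v\|_{L^6(\Omega)}^3$ we obtain the lemma. \qed

\paragraph{Proof of Lemma \ref{finite}.}
Suppose that $\mathcal Z_0=\mathcal Z$ has more than $16^{4n}$ points. A
set of diameter $d$ is covered by $16^4$ cubes of diameter $d/8$.
Choosing each time a cube with the most points, we get sets
$\mathcal Z_0\supset\mathcal Z_1\supset\dots\supset\mathcal Z_n$. Each of
them has at least two points, and their diameters satisfy
$d_{k+1}\le d_k/8$. Fix $Z\in\mathcal Z_n$. Every $\mathcal Z_k$ contains
a point whose distance from $Z$ lies in $[d_k/2,d_k]$. These $n+1$
distances differ pairwise by a factor of at least $4$. So they lie in
different intervals $[r,2r)$, contrary to the hypothesis. \qed

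\begin{thebibliography}{99}
\bibitem{Bo} J.-M. Bony, Solutions globales born\'ees pour les mod\`eles
discrets de l'\'equation de Boltzmann en dimension 1 d'espace,
Journ\'ees \'Equations aux D\'eriv\'ees Partielles (1987).
\bibitem{B} J. Bourgain, Global wellposedness of defocusing critical
nonlinear Schr\"odinger equation in the radial case, J. Amer. Math. Soc.
12 (1999).
\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao,
Global existence and scattering for rough solutions of a nonlinear
Schr\"odinger equation on $\R^3$, Comm. Pure Appl. Math. 57 (2004).
\bibitem{GSV} J. Ginibre, A. Soffer, G. Velo, The global Cauchy problem
for the critical nonlinear wave equation, J. Funct. Anal. 110 (1992).
\bibitem{GV} J. Ginibre, G. Velo, Time decay of finite energy solutions
of the nonlinear Klein--Gordon and Schr\"odinger equations, Ann. Inst.
H. Poincar\'e Phys. Th\'eor. 43 (1985).
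\bibitem{Gr} M. Grillakis, Regularity and asymptotic behaviour of the
wave equation with a critical nonlinearity, Ann. of Math. 132 (1990).
\bibitem{H} L. H\"ormander, Lectures on Nonlinear Hyperbolic Differential
Equations, Springer, 1997.
\bibitem{IMN} S. Ibrahim, N. Masmoudi, K. Nakanishi, Scattering threshold
for the focusing nonlinear Klein--Gordon equation, Anal. PDE 4 (2011).
\bibitem{J} K. J\"orgens, Das Anfangswertproblem im Grossen f\"ur eine
Klasse nichtlinearer Wellengleichungen, Math. Z. 77 (1961).
\bibitem{KM} C. Kenig, F. Merle, Global well-posedness, scattering and
blow-up for the energy-critical focusing non-linear wave equation, Acta
Math. 201 (2008).
\bibitem{MS} C. Morawetz, W. Strauss, Decay and scattering of solutions
of a nonlinear relativistic wave equation, Comm. Pure Appl. Math. 25 (1972).
\bibitem{N} K. Nakanishi, Scattering theory for the nonlinear
Klein--Gordon equation with Sobolev critical power, Internat. Math. Res.
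Notices (1999).
\bibitem{PV} F. Planchon, L. Vega, Bilinear virial identities and
applications, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).
\bibitem{PW} P. I. Plotnikov, W. Weigant, Isothermal Navier--Stokes
equations and Radon transform, SIAM J. Math. Anal. 47 (2015).
\bibitem{R1} T. Roy, Global existence of smooth solutions of a 3D log-log
energy-supercritical wave equation, Anal. PDE 2 (2009).
\bibitem{R2} T. Roy, Global existence of solutions of a loglog
energy-supercritical Klein--Gordon equation, preprint.
\bibitem{SS} J. Shatah, M. Struwe, Well-posedness in the energy space for
semilinear wave equations with critical growth, Internat. Math. Res.
Notices (1994).
\bibitem{Stra} W. Strauss, Decay and asymptotics for $\Box u=F(u)$,
J. Funct. Anal. 2 (1968).
\bibitem{Stri} R. Strichartz, Restrictions of Fourier transforms to
quadratic surfaces and decay of solutions of wave equations, Duke Math.
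J. 44 (1977).
\bibitem{Stru} M. Struwe, Globally regular solutions to the $u^5$
Klein--Gordon equation, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 15 (1988).
\bibitem{T1} T. Tao, Spacetime bounds for the energy-critical nonlinear
wave equation in three spatial dimensions, Dyn. Partial Differ. Equ. 3 (2006).
\bibitem{T2} T. Tao, Global regularity for a logarithmically
supercritical defocusing nonlinear wave equation for spherically
symmetric data, J. Hyperbolic Differ. Equ. 4 (2007).
\end{thebibliography}
\end{document}
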